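\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Bl}{\operatorname{Bl}}
\renewcommand{\theenumi}{\roman{enumi}}

\begin{document}

\title{Whitney towers and Hilbert's tenth problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Whitney towers can be filtered by order or by height. The first filtration has an obstruction theory with values in groups of trees. We show that the second has no effective obstruction theory, already for one disk in the $4$--ball. For every $h\geq 8.5$, no algorithm decides whether a knot in $S^3$ bounds a Whitney tower, or a grope, of height $h$ in $B^4$. For every $h\geq 3.5$, no algorithm decides whether a knot is $(h)$--solvable in the sense of Cochran, Orr and Teichner. These results hold in both the smooth and the topological category. The proof turns a Diophantine equation into a knot. The unknowns become twisting parameters of slice disks, and the equation is recovered from higher-order linking forms.
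\end{abstract}

\maketitle

\section{Introduction}

A Whitney tower records repeated attempts to remove the double points of a surface in a $4$--manifold by Whitney moves. Its size can be measured in two ways. In a tower of large \emph{order}, a Whitney disk may meet the earlier stages, provided that these intersections are paired up in turn. In a tower of large \emph{height}, each stage has to miss the stages below it. The first notion is modelled on the lower central series and the second on the derived series.

Schneiderman and Teichner \cite{ST1} constructed an obstruction theory for the order. A tower of order $n$ has an intersection invariant in a group of trees, and if this invariant vanishes then the order can be raised. For links in $S^3$ the invariant is rationally the leading term of the tree part of the Kontsevich integral; see \cite{CST} for the integral theory. For a knot very little survives: it bounds towers of every order in $B^4$ as soon as its Arf invariant is zero \cite{S2}.

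The height sees much more. Cochran, Orr and Teichner \cite{COT1} used it to define the solvable filtration of the knot concordance group, which organizes the known obstructions to topological sliceness and is nontrivial at all depths \cite{COT2,CT,CHL}. In the introduction to \cite{ST1}, the development of a general obstruction theory for the height is singled out as an open problem. The two lowest steps for knots are governed by the Arf invariant and by algebraic concordance. One might hope that each later step is also governed by an invariant which can be computed, at least in principle, and whose vanishing allows one to add to the tower.

The purpose of this paper is to show that there is no such invariant. The higher obstructions to slicing a knot depend on a sequence of choices, one Lagrangian for each of a sequence of linking forms. We prove that asking whether these choices can be made successfully is as hard as asking whether a polynomial has an integer zero. So the question is undecidable, by Matiyasevich's solution of Hilbert's tenth problem \cite{Mat}.

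Undecidability in dimension four goes back to Markov's theorem on the homeomorphism problem, where the difficulty is placed in the fundamental group of the input. Our input is a knot diagram, and the ambient manifold is $B^4$. In this setting NP--hardness results are known, for example for the $4$--ball Euler characteristic of links \cite{MRST}. Diophantine equations have appeared before in the theory of Whitney towers, in the indeterminacy of the order $2$ invariants of spheres \cite{ST2}. Our theorems are also similar in spirit to Roman'kov's theorem that equations in free metabelian groups are undecidable \cite{R}.

Most of our tools are standard. The use of infections with large signature to force a curve deep into the derived series comes from \cite{COT2,CT}. The use of linking forms to show that other curves survive comes from \cite{CHL}. The bounds that make the construction effective are due to Cha \cite{Ch1}, and the twisted slice disks are halves of Zeeman's twist-spun spheres \cite{Z}. What is new is the way in which these are assembled to do arithmetic.

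We close by saying what is not proved here. Whether sliceness itself is decidable is an open question \cite{Man}, and we do not answer it. Our knots with integer solutions bound towers of a prescribed finite height, and we do not claim that they are slice. We also do not know whether the bounds $3.5$ and $8.5$ are optimal.

\section{Statement of results}

Let $h$ be a nonnegative integer or half-integer. For a knot $K\subset S^3$ consider the following statements, whose terms are defined in \cite[Sections 7, 8]{COT1}.
\begin{enumerate}
\item[(a)] $K$ bounds an embedded framed grope of height $h+2$ in $B^4$.
\item[(b)] $K$ bounds a Whitney tower of height $h+2$ in $B^4$.
\item[(c)] $K$ is $(h)$--solvable.
\end{enumerate}
Statement (a) implies (b) by \cite[Corollary 2]{S1}, and each of them implies (c) by \cite[Theorems 8.11, 8.12]{COT1}. Each statement becomes stronger as $h$ increases, and each has a smooth and a topological version. We recall the definitions needed for the proofs in Sections~\ref{sec:solutions} and~\ref{sec:gropes}.

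\subsection{Knots from polynomials}

\begin{thm}\label{thm:main}
Fix an integer $n\geq 3$. There is an algorithm which assigns to each polynomial $p$ with integer coefficients, in any number of variables, a diagram of an $(n)$--solvable knot $K_p\subset S^3$ with the following properties.
\begin{enumerate}
\item If $p$ has an integer zero, then $K_p$ is smoothly $(n+1)$--solvable.
\item If $K_p$ is topologically $(n.5)$--solvable, then $p$ has an integer zero.
\end{enumerate}
\end{thm}

For larger $n$ the positive half of this theorem can be realized in the $4$--ball.

\begin{thm}\label{thm:grope}
If $n\geq 6$, then $K_p$ bounds a smoothly embedded framed grope of height $n+2$ in $B^4$. If moreover $p$ has an integer zero, then $K_p$ bounds one of height $n+3$.
\end{thm}

Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof-main} and Theorem~\ref{thm:grope} in Section~\ref{sec:gropes}.

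\subsection{Undecidability}

\begin{thm}\label{thm:undecidable}
In either the smooth or the topological category, none of the following properties of a knot in $S^3$ can be decided by an algorithm from a diagram:
\begin{enumerate}
\item being $(h)$--solvable, for any fixed $h\geq 3.5$;
\item bounding a Whitney tower of height $h$ in $B^4$, for any fixed $h\geq 8.5$;
\item bounding an embedded framed grope of height $h$ in $B^4$, for any fixed $h\geq 8.5$.
\end{enumerate}
In each case, the set of diagrams of knots which fail to have the property is not recursively enumerable.
\end{thm}

\begin{proof}
In (i) choose $n$ with $h\in\{n+\frac12,n+1\}$. In (ii) and (iii) choose $n$ with $h-2\in\{n+\frac12,n+1\}$. By Theorems~\ref{thm:main} and~\ref{thm:grope} and the implications among (a), (b) and (c), the knot $K_p$ has the property in question if and only if $p$ has an integer zero. The set of polynomials with no integer zero is not recursively enumerable \cite{Mat}.
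\end{proof}

The last sentence of the theorem rules out more than a computable invariant. No system of obstructions whose nonvanishing can be certified by a finite computation is complete, even if the certificate has to be found by an unbounded search. Since all the knots $K_p$ are $(n)$--solvable, the failure occurs within a single step of the filtration. Writing $\mathcal F_h$ for the group of concordance classes of $(h)$--solvable knots, there is no algorithm to decide whether a knot in $\mathcal F_n$ is zero in $\mathcal F_n/\mathcal F_{n.5}$, for any $n\geq 3$.

\subsection{The idea of the construction}

The knot $F\#{-F}$ has an infinite family of slice disks, obtained by twisting one summand about the meridian. If the Alexander module of $F$ has a Jordan block, the twisting parameter appears as an integer coefficient in the Alexander module of the disk. We use two nested copies of this family to build a \emph{cell}. A cell provides elements $U$, $X=xU$ and $Y=yU$ in a second-order Alexander module, where the integers $x$ and $y$ depend on the slice disk and are arbitrary.

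Next, for two elements $u$ and $v$ of this module, we arrange that a certain curve lies one step deeper in the derived series exactly when $v$ is an integer multiple of $u$. Such \emph{tests} express addition and multiplication of the parameters. Finally, infections of large signature force every test to be passed. The main point is that this forcing applies to an arbitrary $(n.5)$--solution, which need not resemble any of our slice disks.

\section{Solutions, infection and linking forms}

\subsection{Solutions}\label{sec:solutions}

Write $E(K)$ for the exterior of a knot $K$ and $M(K)$ for its zero surgery. The derived series of a group $G$ is denoted by $G^{(j)}$.

An \emph{$(n)$--solution} for $K$ is a compact spin $4$--manifold $W$ with boundary $M(K)$, such that $H_1(M(K))\to H_1(W)$ is an isomorphism and the following holds for $G=\pi_1W$. There are classes $\ell_i,d_i\in H_2(W;\Z[G/G^{(n)}])$ which project to a basis of $H_2(W;\Z)$, the equivariant intersection and self-intersection numbers of the $\ell_i$ vanish, and $\ell_i\cdot d_k=\delta_{ik}$. It is an \emph{$(n.5)$--solution} if the $\ell_i$ lift to $\Z[G/G^{(n+1)}]$--coefficients, still with vanishing intersection and self-intersection numbers. The knot is \emph{$(h)$--solvable} if it has an $(h)$--solution. A knot is $(0)$--solvable exactly when its Arf invariant is zero.

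The rational derived series is defined by $G_0=G$ and $G_{j+1}=\ker(G_j\to H_1(G_j;\Q))$. It satisfies $G^{(j)}\subset G_j$. Put
\[
\Gamma_j=G/G_j,\qquad A_j=G_j/G_{j+1}.
\]
The group $\Gamma_j$ is poly-(torsion-free abelian), or PTFA, and $\Gamma_j^{(j)}=1$. The group $A_j$ is torsion-free abelian, and $A_j\otimes\Q=H_1(W;\Q\Gamma_j)$. We usually write it additively. With $[g,a]=gag^{-1}a^{-1}$, the class of $[g,a]$ for $a\in G_j$ is $(g-1)a$.

\subsection{Infection}

Let $\eta_1,\dots,\eta_k\subset E(K)$ form an unlink in $S^3$, and let $J_1,\dots,J_k$ be knots. The \emph{infection} $K'=K(\eta_i,J_i)$ is obtained by tying $J_i$ into the strands of $K$ that pass through a disk bounded by $\eta_i$. Equivalently, a neighborhood of $\eta_i$ is replaced by $E(J_i)$, with the meridian of $J_i$ parallel to $\eta_i$. There is a degree one \emph{collapse} $M(K')\to M(K)$, which maps each $E(J_i)$ to a solid torus. It is onto on fundamental groups, and the kernel is normally generated by the commutator subgroups of the groups $\pi_1E(J_i)$.

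Any finite list of conjugacy classes in $\pi_1E(K)$ can be represented by curves which extend a given unlink to a larger unlink. To do this, start with small split circles and push fingers of $K$ through them, which suffices because meridians generate $\pi_1E(K)$. This procedure is effective, and so is drawing a diagram of an infection.

\begin{lem}\label{lem:depth}
Suppose that all $\eta_i$ lie in $\pi_1M(K)^{(j)}$, and let $\pi=\pi_1M(K')$. Then each $\pi_1E(J_i)$ maps into $\pi^{(j)}$, and the kernel of the collapse lies in $\pi^{(j+1)}$.
\end{lem}

\begin{proof}
Let $N\subset\pi$ be the normal closure of the groups $\pi_1E(J_i)$. The kernel of the collapse lies in $[N,N]$. So the meridians of the $J_i$, which normally generate $N$, lie in $\pi^{(j)}[N,N]$. The image of $N$ in the solvable group $\pi/\pi^{(j)}$ is therefore perfect, hence trivial.
\end{proof}

The next lemma is well known; compare \cite[Section 3]{COT2}.

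\begin{lem}\label{lem:build}
Let $D$ be a smooth slice disk for $K$.
\begin{enumerate}
\item If the $J_i$ have smooth slice disks $D_i$, then $K'$ has a smooth slice disk $D'$. The maps to $\pi_1(B^4\setminus D')$ from $\pi_1(E(K)\setminus\bigcup\eta_i)$ and from $\pi_1E(J_i)$ factor through $\pi_1(B^4\setminus D)$ and $\pi_1(B^4\setminus D_i)$, respectively.
\item If the $J_i$ have Arf invariant zero and the $\eta_i$ lie in $\pi_1(B^4\setminus D)^{(n)}$, then $K'$ is smoothly $(n)$--solvable.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The disks $D_i$ give concordances from the $J_i$ to the unknot. Parallel copies of these give a concordance from $K'$ to $K$, which we cap off with $D$.

(ii) Take $(0)$--solutions $W_i$ for the $J_i$. Glue them to the exterior of $D$, identifying the surgery solid torus in $M(J_i)$ with a neighborhood of $\eta_i$. The result $W$ is spin, has boundary $M(K')$, and has $H_1(W)\cong\Z$ and $H_2(W)=\bigoplus H_2(W_i)$. As in Lemma~\ref{lem:depth}, each $\pi_1W_i$ maps into $\pi_1W^{(n)}$. So the bases of the $H_2(W_i)$ lift to the required classes.
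\end{proof}

\subsection{Linking forms and signatures}

Let $M=M(K)$ and let $\phi\colon\pi_1M\to\Gamma$ be a nontrivial homomorphism to a PTFA group. Then $\Q\Gamma$ is an Ore domain, with skew field of fractions $\cK$, and $H_1(M;\Q\Gamma)$ is a torsion module \cite[Section 2]{COT1}. It carries a sesquilinear \emph{linking form}
\[
\Bl(x,y)=q^{-1}(C\cdot y)\in\cK/\Q\Gamma,\qquad\text{where }\partial C=qx,\quad 0\neq q\in\Q\Gamma .
\]
For $\Gamma=\Z$ this is the classical Blanchfield form $\Bl_K$. The following formulas are due to Leidy \cite{L}.

\begin{lem}\label{lem:link}
Let $\phi\colon\pi_1M(K')\to\Gamma$ factor through the collapse, and put $s_i=\phi(\eta_i)$.
\begin{enumerate}
\item If all $s_i=1$, the collapse induces an isomorphism on $H_1(-;\Q\Gamma)$ which preserves $\Bl$.
\item Suppose that $s_i\neq1$. Elements $x,y$ of the Alexander module of $J_i$ define classes in $H_1(M(K');\Q\Gamma)$, and for $f,g\in\Q\Gamma$
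\[
\Bl(fx,gy)=f\cdot\Bl_{J_i}(x,y)|_{t=s_i}\cdot\bar g .
\]
If $\Bl_{J_i}(x,y)\neq0$ then $\Bl(x,y)\neq0$. These classes are orthogonal to all classes carried by the other $E(J_k)$.
\end{enumerate}
\end{lem}

\begin{proof}
In (i) the coefficients are untwisted on each $E(J_i)$, where the collapse is a homology equivalence. In (ii) the $\Gamma$--cover of $E(J_i)$ is a union of copies of its infinite cyclic cover. We may take $q=\Delta_{J_i}(s_i)$ and choose $C$ in one of these copies. This gives the formula and the orthogonality. The nonvanishing holds because $\Q\Gamma$ is a free $\Q[s_i^{\pm1}]$--module, with one summand for each coset of $\langle s_i\rangle$.
\end{proof}

Let $\rho(M,\phi)$ be the von Neumann $\rho$--invariant, and let $\rho_0(J)$ be the integral of the Levine--Tristram signature function of $J$ over the circle of length one. The number $\rho_0$ is additive under connected sum, changes sign under $J\mapsto-J$, and vanishes on slice knots. We use the following published results, in which all groups $\Gamma$ are PTFA and solutions may be topological.

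\begin{itemize}
\item[\bf(F1)] \cite[Theorem 4.2]{COT1} If $W$ is an $(n.5)$--solution for $K$, $\Gamma^{(n+1)}=1$, and $\phi\colon\pi_1W\to\Gamma$ is a homomorphism, then $\rho(M(K),\phi)=0$.

\item[\bf(F2)] \cite[Theorem 6.3]{CHL} If $W$ is a $(j)$--solution for $K$, $\Gamma^{(j)}=1$, and $\phi\colon\pi_1W\to\Gamma$ is nontrivial on $\pi_1M(K)$, then $\Bl(x,y)=0$ for all $x,y$ in the kernel of $H_1(M(K);\Q\Gamma)\to H_1(W;\Q\Gamma)$.

\item[\bf(F3)] \cite[Proposition 3.2]{COT2}, \cite[Lemma 2.3]{CHL} If $\phi\colon\pi_1M(K')\to\Gamma$ factors through the collapse, then
\[
\rho(M(K'),\phi)=\rho(M(K),\phi)+\sum_{\phi(\eta_i)\neq1}\rho_0(J_i).
\]

\item[\bf(F4)] \cite{Ch1} There is an explicit universal constant $C$ such that $|\rho(M(K),\phi)|\leq C\cdot c$ for every $\phi$, whenever $K$ has a diagram with $c$ crossings.

\item[\bf(F5)] \cite{CT}, see also \cite{H}. There is a knot $J_0$ with $\rho_0(J_0)>0$ which bounds a smoothly embedded framed grope of height $2$ in $B^4$. In particular, its Arf invariant is zero.
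\end{itemize}

Given a diagram of $K$ with $c$ crossings, call a knot $J$ \emph{heavy for $K$} if it is a connected sum of copies of $J_0$ and $\rho_0(J)>C\cdot c$. A heavy knot can be computed from the diagram.

\subsection{Two slice knots}\label{sec:blocks}

Let $\Phi=t^2-t+1$. It divides $t^6-1$ exactly once.

\emph{The knot $S$.} Let $S$ be the square knot, and let $c$ be an unknotted curve representing a generator of the Alexander module of its first trefoil summand. Then
\begin{equation}\label{eq:S}
(t^6-1)c=0,\qquad \Bl_S(c,c)=r/\Phi\quad\text{with $r\in\Q[t^{\pm1}]$ prime to $\Phi$.}
\end{equation}

\emph{The knot $Q$.} Let $F$ be a knot with Alexander module $\Z[t^{\pm1}]/(\Phi^2)$, such as $8_{20}$, and let $a$ be an unknotted curve representing a generator. Put $Q=F\#{-F}$, and let $a'$ be the mirror image of $a$ in the second summand. Write $b=(t^6-1)a$. The Blanchfield form is nonsingular, so $\Bl_F(a,a)$ has denominator exactly $\Phi^2$. Hence
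\begin{equation}\label{eq:Q}
(t^6-1)b=0,\qquad \Bl_Q(b,a)\neq0,\qquad \Bl_Q(b,b)=\Bl_Q(b,a')=0 .
\end{equation}

For a knot $J$, let $Q[J]$ be the infection of $Q$ along $a$ by $J$ and along $a'$ by $-J$. It has the same Alexander module as $Q$, and $Q[J]=F'\#{-F'}$ for $F'=F(a,J)$.

\begin{lem}\label{lem:twist}
For every $J$ and every $k\in\Z$, the knot $Q[J]$ has a smooth slice disk in whose Alexander module $a'-a=kb$.
\end{lem}

\begin{proof}
The standard slice disk for $F'\#{-F'}$ has exterior $E(F')\times I$, and the groups of both summands map identically to $\pi_1E(F')$. Rotating the second summand $6k$ times about its axis defines a diffeomorphism of $(S^3,Q[J])$. It conjugates the group of that summand by the $6k$-th power of the meridian. Reparametrize the boundary of the standard disk by this diffeomorphism. In the new Alexander module
\[
a'=t^{6k}a=(1+(t^6-1))^ka=a+kb. \qedhere
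\]
\end{proof}

\section{The knot associated to a polynomial}

\subsection{Arithmetic by tests}

Take symbols $U_i,X_i,Y_i$ for $i=1,\dots,m$. We call the index $i$ a \emph{cell}. A \emph{test} is a pair $(u,v)$ of integer linear combinations of these symbols. If the symbols are interpreted as elements of an abelian group, the test is \emph{passed} if $v\in\Z u$.

\begin{lem}\label{lem:tests}
From $p$ one can compute $m$ and a finite set of tests, which includes all $(U_i,X_i)$ and $(U_i,Y_i)$, such that the following hold.
\begin{enumerate}
\item If $p$ has an integer zero, there are integers $x_i,y_i$ such that all the tests are passed in any abelian group in which $X_i=x_iU_i$ and $Y_i=y_iU_i$.
\item Suppose that in some abelian group the $U_i$ are linearly independent over $\Z$, and every test with $u\neq0$ is passed. Then $p$ has an integer zero.
\end{enumerate}
\end{lem}

\begin{proof}
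By introducing new variables, replace $p=0$ by a system of equations of the forms $z_j=k$ with $k\in\Z$, $z_j+z_{j'}=z_{j''}$ and $z_jz_{j'}=z_{j''}$. Use one cell $j$ for each variable, with $x_j$ playing the role of $z_j$, and one further cell $i$ for each equation. The three forms are expressed by
\begin{gather*}
k=x_j;\qquad\qquad
x_i=x_j,\quad y_i=x_{j'},\quad x_i+y_i=x_{j''};\\
x_i=x_j,\quad y_i=x_{j''},\quad y_i=x_ix_{j'} .
\end{gather*}
Each linear condition here has the form $f=x_j$, where $f$ is one of $k$, $x_i$, $y_i$, $x_i+y_i$, and $i\neq j$. Let $V$ be the corresponding one of $kU_i$, $X_i$, $Y_i$, $X_i+Y_i$, and use the test
\[
(U_i+U_j,\ V+X_j).
\]
For a condition $y_i=x_ix_j$ use the test
\[
(X_i+U_j,\ Y_i+X_j).
\]
If the conditions hold, each of these tests is passed with multiplier $x_j$. This gives (i).

In (ii), the tests $(U_i,X_i)$ and $(U_i,Y_i)$ define integers $x_i$ and $y_i$. In each of the other tests $u\neq0$, since its $U_j$--coefficient is $1$. Comparing $U_j$--coefficients shows that the multiplier is $x_j$. Comparing $U_i$--coefficients then gives the condition.
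\end{proof}

\subsection{The stages}\label{sec:stages}

We construct knots $K_0,K_1,\dots,K_n=K_p$, and write $M_j=M(K_j)$. At stage $j\geq1$, the knot $K_j$ is obtained by infecting $K_{j-1}$ along an unlink whose components lie in $\pi_1M_{j-1}^{(j)}$. Each inserted knot exterior is based so that its meridian collapses to the named element. An element named at one stage is lifted arbitrarily to the later stages. By Lemma~\ref{lem:depth},
\begin{equation}\label{eq:stable}
\pi_1M_k/\pi_1M_k^{(j+1)}\ \cong\ \pi_1M_{j-1}/\pi_1M_{j-1}^{(j+1)}\qquad\text{for }k\geq j\geq 1,
\end{equation}
so the choice of lifts will not matter.

\emph{Stage $0$.} Let $K_0$ be the connected sum of $m$ copies of $Q$. We regard it as an infection of the unknot along meridians. Let $t$ be the meridian, let $a_i,a_i'$ be the two curves of the $i$th copy, and put
\[
b_i=[t^6,a_i],\qquad w_i=a_i'a_i^{-1}.
\]
These elements lie in $\pi_1M_0^{(1)}$.

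\emph{Stage $1$.} Choose $J_1$ heavy for $K_0$. For each $i$, infect along $a_i$ by the connected sum $2^iJ_1$, along $a_i'$ by $-2^iJ_1$, and along $b_i$ by $Q$. In this new copy of $E(Q)$, call the meridian $s_i$ and the two curves $\alpha_i,\alpha_i'$. Define elements of $\pi_1M_1^{(2)}$ by
\[
U_i=[s_i^6,\alpha_i],\qquad X_i=[w_i,\alpha_i],\qquad Y_i=\alpha_i'\alpha_i^{-1}.
\]
Writing linear combinations as products, each test $\tau$ of Lemma~\ref{lem:tests} becomes a pair $(u_\tau,v_\tau)$ of elements of $\pi_1M_1^{(2)}$.

\emph{Stage $2$.} Choose $J_2$ heavy for $K_1$. For each $i$, infect along $\alpha_i$ by $2^iJ_2$ and along $\alpha_i'$ by $-2^iJ_2$. For each test $\tau$, infect along $u_\tau$ by $S$, and let $c_\tau$ be the curve $c$ in this copy of $E(S)$. Put
\[
\gamma_{\tau,3}=[v_\tau^6,c_\tau]\in\pi_1M_2^{(3)}.
\]

\emph{Stage $j$, for $3\leq j<n$.} Infect along each $\gamma_{\tau,j}$ by $S$. Let $\gamma_{\tau,j+1}\in\pi_1M_j^{(j+1)}$ be the curve $c$ in the new copy of $E(S)$.

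\emph{Stage $n$.} Choose $J_n$ heavy for $K_{n-1}$, and infect along each $\gamma_{\tau,n}$ by $J_n$.

The curves $a_i,a_i'$, and likewise $\alpha_i,\alpha_i'$, are the fixed curves of Section~\ref{sec:blocks}, and they form an unlink. The curves $b_i$, $u_\tau$ and $\gamma_{\tau,3}$ are drawn by the finger move procedure. The stated positions in the derived series follow from Lemma~\ref{lem:depth}. Every step is effective.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof-main}

\subsection{From integers to slice disks}

\begin{prop}\label{prop:yes}
The knot $K_2$ is smoothly slice. If $p$ has an integer zero, then $K_2$ has a smooth slice disk $D$ such that every $\gamma_{\tau,3}$ lies in $\pi_1(B^4\setminus D)^{(4)}$.
\end{prop}

\begin{proof}
The knot $K_2$ is obtained from $\#_i\,Q[2^iJ_1]$ by infecting along the $b_i$ by $Q[2^iJ_2]$, and then along the $u_\tau$ by $S$. All these knots are slice. Given integers $x_i,y_i$, use the disk of Lemma~\ref{lem:twist} with $k=6x_i$ for $Q[2^iJ_1]$, and with $k=y_i$ for $Q[2^iJ_2]$. Lemma~\ref{lem:build}(i) gives a slice disk $D$ for $K_2$. Let $G=\pi_1(B^4\setminus D)$.

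The first twisting gives $w_i\equiv b_i^{6x_i}\equiv s_i^{6x_i}$ modulo $G^{(2)}$. The group of $Q[2^iJ_2]$ maps into $G^{(1)}$, so relations in the Alexander module of its slice disk hold in $G^{(2)}/G^{(3)}$. In this abelian group, \eqref{eq:Q} and the second twisting give
\[
X_i=(s_i^{6x_i}-1)\alpha_i=x_i(s_i^6-1)\alpha_i=x_iU_i,\qquad Y_i=y_iU_i .
\]

Now suppose that $p$ has an integer zero, and take the $x_i,y_i$ from Lemma~\ref{lem:tests}(i). Then for each test $v_\tau\equiv u_\tau^k$ modulo $G^{(3)}$, for some $k\in\Z$. The group of the corresponding copy of $S$ maps into $G^{(2)}$. So in $G^{(3)}/G^{(4)}$ we have $\gamma_{\tau,3}=(u_\tau^{6k}-1)c_\tau$, which is zero by \eqref{eq:S}.
\end{proof}

By Lemma~\ref{lem:build}(i), the knot $K_{n-1}$ is slice as well. Since $\gamma_{\tau,n}\in\pi_1M_{n-1}^{(n)}$, Lemma~\ref{lem:build}(ii) shows that $K_p$ is $(n)$--solvable.

Suppose that $p$ has an integer zero, and build the slice disks of $K_3,\dots,K_{n-1}$ from the disk $D$ of Proposition~\ref{prop:yes}. If $\gamma_{\tau,j}$ lies in the $(j+1)$st derived subgroup of the disk group, then so does the whole group of the copy of $S$ inserted along it. Hence $\gamma_{\tau,j+1}$ lies in the $(j+2)$nd. By induction, $\gamma_{\tau,n}$ lies in the $(n+1)$st derived subgroup for the slice disk of $K_{n-1}$. Lemma~\ref{lem:build}(ii) now proves part (i) of Theorem~\ref{thm:main}.

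\subsection{Setting up the converse}

For the rest of this section, $W$ is a topological $(n.5)$--solution for $K_p$ and $G=\pi_1W$. The groups $G_j$, $\Gamma_j$ and $A_j$ are as in Section~\ref{sec:solutions}. Two observations will be used repeatedly.

First, let $1\leq j\leq n$. The curves of stage $j$ and of all later stages are trivial in $\Gamma_j$. By Lemma~\ref{lem:link}(i) we may therefore compute the linking form over $\Q\Gamma_j$ in $M_{j-1}$. There Lemma~\ref{lem:link}(ii) applies to the knots inserted at stage $j-1$. Since $W$ is a $(j)$--solution, (F2) says:
\begin{equation}\label{eq:iso}
\text{if $x,y\in H_1(M_{j-1};\Q\Gamma_j)$ vanish in $A_j\otimes\Q$, then $\Bl(x,y)=0$.}
\end{equation}

Second, let $1\leq j\leq n$ and let $\phi\colon G\to\Gamma$ be a homomorphism to a PTFA group with $\Gamma^{(j+1)}=1$. By \eqref{eq:stable}, its restriction to $\pi_1M_n$ factors through $\pi_1M_{j-1}$, and it kills the curves of all stages after $j$. So (F1) and (F3) give
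\begin{equation}\label{eq:rho}
0=\rho(M_{j-1},\phi)+\sum_{\phi(\eta)\neq1}\rho_0(J_\eta),
\end{equation}
where $\eta$ runs over the curves of stage $j$ and $J_\eta$ is the knot inserted along $\eta$. The slice knots $Q$ and $S$ contribute nothing to this sum.

\subsection{The tests are passed}

\begin{lem}\label{lem:passed}
For every test $\tau$, either $u_\tau=0$ in $A_2$, or $v_\tau\in\Z u_\tau$ in $A_2$.
\end{lem}

\begin{proof}
Apply \eqref{eq:rho} with $j=n$ and $\Gamma=\Gamma_{n+1}$. Each $\gamma_{\tau,n}$ which is nontrivial in $\Gamma_{n+1}$ contributes $\rho_0(J_n)$, and this exceeds $|\rho(M_{n-1},\phi)|$ by (F4). Hence every $\gamma_{\tau,n}$ lies in $G_{n+1}$.

Let $3\leq j<n$ and suppose that $\gamma_{\tau,j}\notin G_{j+1}$. Then \eqref{eq:S} and Lemma~\ref{lem:link}(ii) give $\Bl(\gamma_{\tau,j+1},\gamma_{\tau,j+1})\neq0$ over $\Q\Gamma_{j+1}$. By \eqref{eq:iso}, $\gamma_{\tau,j+1}\notin G_{j+2}$. Descending induction on $j$ now shows that $\gamma_{\tau,3}\in G_4$. That is, $\gamma_{\tau,3}$ vanishes in $A_3$.

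Let $u$ and $w$ be the images of $u_\tau$ and $v_\tau^6$ in $\Gamma_3$. They lie in the abelian subgroup $A_2$, which we write multiplicatively for the moment. Assume that $u\neq1$. In $H_1(M_2;\Q\Gamma_3)$ we have $\gamma_{\tau,3}=(w-1)c_\tau$, so by \eqref{eq:iso} and \eqref{eq:S}
\[
0=\Bl(\gamma_{\tau,3},\gamma_{\tau,3})=\frac{r(u)}{\Phi(u)}\,(2-w-w^{-1})\quad\text{in }\cK/\Q\Gamma_3 .
\]
Thus $r(u)(2-w-w^{-1})\in\Phi(u)\,\Q\Gamma_3$. Project to the summand $\Q[u^{\pm1}]$ of $\Q\Gamma_3$. If $w\notin\langle u\rangle$, the projection shows that $\Phi$ divides $2r$, which is false. So $w=u^k$ for some $k$, and $\Phi$ divides $2-t^k-t^{-k}$. Evaluating at a primitive sixth root of unity shows that $6$ divides $k$. Since $A_2$ is torsion-free, $v_\tau=u^{k/6}$ in $A_2$.
\end{proof}

\subsection{The cells do not degenerate}

A test says nothing when $u_\tau=0$. We must therefore exclude solutions in which the $U_i$ vanish, as they would if a twisting parameter were infinite. This is the purpose of the pairs of opposite infections at stages $1$ and $2$.

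\begin{lem}\label{lem:nondeg}
For every $i$ we have $b_i\neq0$ in $A_1$ and $U_i\neq0$ in $A_2$.
\end{lem}

\begin{proof}
We prove both statements at once. Let $j\in\{1,2\}$, and consider the $i$th copy of $Q$ inserted at stage $j-1$. Denote its meridian by $s$ and its curves by $a,a'$, and put $b=(s^6-1)a$. We show that if $s\neq1$ in $\Gamma_j$, then $b\neq0$ in $A_j$. For $j=1$ the hypothesis holds because $s=t$. For $j=2$ it is the conclusion for $j=1$, because then $s=s_i$ equals $b_i$ in $\Gamma_2$.

Suppose that $b=0$ in $A_j$. Let $B\subset A_j\otimes\Q$ be the $\Q\Gamma_j$--submodule generated by $a'$. For every $f\in\Q\Gamma_j$, \eqref{eq:Q} and Lemma~\ref{lem:link}(ii) give
\[
\Bl(b,\,a-fa')=\Bl(b,a)\neq0 .
\]
By \eqref{eq:iso}, $a-fa'$ is nonzero in $A_j\otimes\Q$. Hence $a\notin B$.

Now let $\Gamma=\Gamma_{j+1}/(A_j\cap B)$. This group is an extension of $\Gamma_j$ by a torsion-free abelian group, so it is PTFA and $\Gamma^{(j+1)}=1$. In it $a\neq1$ and $a'=1$. Equation \eqref{eq:rho} reads
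\[
0=\rho(M_{j-1},\phi)+\rho_0(J_j)\sum_{k=1}^m\epsilon_k2^k,\qquad\epsilon_k\in\{-1,0,1\},\quad\epsilon_i=1 .
\]
The sum is a nonzero integer, because its last nonzero term is larger in absolute value than all the earlier ones together. Since $J_j$ is heavy for $K_{j-1}$, this contradicts (F4).
\end{proof}

\begin{lem}\label{lem:indep}
The elements $U_1,\dots,U_m$ of $A_2$ are linearly independent.
\end{lem}

\begin{proof}
By Lemmas~\ref{lem:passed} and~\ref{lem:nondeg}, the test $(U_i,Y_i)$ is passed. So $\alpha_i'-\alpha_i-y_iU_i$ vanishes in $A_2$ for some integer $y_i$. Suppose that $\sum_kn_kU_k$ also vanishes in $A_2$. All the $s_k$ are nontrivial in $\Gamma_2$, so Lemma~\ref{lem:link}(ii) applies to each copy of $Q$ inserted at stage $1$, and different copies are orthogonal. By \eqref{eq:iso} and \eqref{eq:Q},
\[
0=\Bl\Big(\sum_kn_kU_k,\ \alpha_i'-\alpha_i-y_iU_i\Big)=-n_i\Bl(U_i,\alpha_i).
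\]
Here $\Bl(U_i,\alpha_i)$ is a nonzero element of the rational vector space $\cK/\Q\Gamma_2$. Hence $n_i=0$.
\end{proof}

Lemmas~\ref{lem:passed} and~\ref{lem:indep} are the hypotheses of Lemma~\ref{lem:tests}(ii) for the group $A_2$. So $p$ has an integer zero, and the proof of Theorem~\ref{thm:main} is complete. \hfill$\square$

\section{Proof of Theorem~\ref{thm:grope}}\label{sec:gropes}

Proposition~\ref{prop:yes} only says that the curves $\gamma_{\tau,3}$ bound \emph{maps} of gropes of height $4$ in the complement of a slice disk. The known ways of building gropes on an infected knot \cite{CT,H,Ch2} start from embedded ones. We bridge this gap by showing that singularities high enough in a grope can be removed. The method is the tubing technique of Freedman and Quinn \cite[Chapters 1, 2]{FQ}. Everything in this section is smooth.

\subsection{Gropes and their dual tori}

A grope of height $1$ is a compact connected oriented surface with one boundary circle. A grope of height $j+1$ is obtained from one of height $j$ by attaching such a surface along each curve of a symplectic basis on each top stage surface. These basis curves are the \emph{tips} of the grope of height $j$. We write $\cG_i$ for the union of the first $i$ stages of $\cG$.

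An embedded grope is \emph{framed} if, whenever a surface $B$ is attached to a surface $\Sigma$, the normal field of $\partial B$ in $\Sigma$ extends to a nowhere zero normal field on $B$. A framed grope has a neighborhood of the form $N^3\times\mathbb R$, with the grope in $N^3\times0$. In particular it has disjoint parallel copies.

Let $B$ be attached to $\Sigma$ along a basis curve, and let $a\subset\Sigma$ be the dual basis curve. The \emph{dual torus} $T_B$ is the normal circle bundle of $\Sigma$ over a curve parallel to $a$. It is embedded with trivial normal bundle, and it meets the grope in a single point, which lies in $B$. Dual tori of different radii are disjoint. The punctured torus $T_B$ shows that, in the complement of the grope,
\begin{equation}\label{eq:meridian}
\text{a meridian of $B$ is the commutator of a meridian of $\Sigma$ and a push-off of $a$.}
\end{equation}

\subsection{Raising the height}

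\begin{lem}\label{lem:raise}
Let $\cG\subset B^4$ be an embedded framed grope of height $j$ bounded by a knot, and let $1\leq r\leq j-1$. Suppose that the fundamental groups of the top stage surfaces map into $\pi_1(B^4\setminus\cG_{j-1})^{(r)}$. Then $\cG$ extends to an embedded framed grope of height $j+r$.
\end{lem}

\begin{proof}
By induction on $r$, it is enough to add one stage so that the fundamental groups of the new surfaces map into $\Pi^{(r-1)}$, where $\Pi=\pi_1(B^4\setminus\cG)$.

Let $N_i\subset\Pi$ be the normal closure of the meridians of stages $i,\dots,j$. Then $N_1=\Pi$, and $\Pi/N_{i+1}=\pi_1(B^4\setminus\cG_i)$ for $i<j$. A basis curve $a$ of stage $i<j$ bounds a subgrope in the complement of $\cG_i$. By hypothesis, the tips of this subgrope lie in the $r$th derived subgroup of $\Pi/N_{i+1}$. So $a$, pushed off in the direction of the subgrope, lies in $\Pi^{(r)}N_{i+1}$. Now \eqref{eq:meridian} gives $N_{i+1}\subset[N_i,N_i]\,\Pi^{(r)}$, and hence $N_i\subset\Pi^{(i-1)}\Pi^{(r)}$. Since $r\leq j-1$, we conclude that
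\[
N_j\subset\Pi^{(r)},\qquad N_{j-1}\subset\Pi^{(r-1)}.
\]
It follows that every push-off of a tip lies in $\Pi^{(r)}$. It also follows that the dual torus of each top stage surface has fundamental group mapping into $\Pi^{(r-1)}$.

Each tip therefore bounds a generically immersed surface $B$, with interior in $B^4\setminus\cG$, whose fundamental group maps into $\Pi^{(r-1)}$. We correct these surfaces in two steps.

First, fix the framing of each $B$ by boundary twists. Each twist creates one intersection between $B$ and the top stage surface $\Sigma$ to which it is attached. Remove this point by tubing $B$ into a parallel copy of $T_\Sigma$, along an arc in $\Sigma$ which avoids the tips. Such arcs exist because the complement of the tips in $\Sigma$ is connected. The interiors of the new surfaces are now disjoint from $\cG$ again.

Second, each new surface $B$ has a dual torus $T_B$. If the radii are small and distinct, these tori are disjoint, and $T_B$ meets the union of $\cG$ and the new surfaces in just one point of $B$. Its fundamental group is generated by a meridian of stage $j$ and a push-off of a tip, so it maps into $\Pi^{(r)}$. At each double point of the new surfaces, choose one sheet, lying in $B$ say. Tube the other sheet into a parallel copy of $T_B$ along an arc in $B$. We use disjoint arcs and a separate copy for each double point. This removes all the double points.

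Both kinds of tubing replace a surface by its connected sum with a torus having trivial normal bundle. They therefore preserve the framing, and they preserve the condition that the fundamental group maps into $\Pi^{(r-1)}$.
\end{proof}

\subsection{Infection and gropes}

\begin{prop}\label{prop:satellite}
Let $D$ be a slice disk for $K$, and let $\eta_1,\dots,\eta_k\subset E(K)$ be an unlink whose components lie in $\pi_1(B^4\setminus D)^{(r)}$, where $r\geq1$. Suppose that $J$ bounds an embedded framed grope of height $j\geq r+1$ in $B^4$. Then the infection of $K$ by $J$ along all the $\eta_i$ bounds an embedded framed grope of height $j+r$ in $B^4$.
\end{prop}

\begin{proof}
Regard the grope for $J$ as a framed grope $\cG_J\subset B^3\times I$ whose bottom stage is a cobordism from a knotted arc of type $J$ to the trivial arc. The complement of a neighborhood of $\cG_J$ has fundamental group normally generated by the meridians of the surfaces. By \eqref{eq:meridian}, it is normally generated by the meridian of the bottom stage alone.

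Thicken the disks bounded by the $\eta_i$ to disjoint balls, each meeting $K$ in parallel strands. In the product of each ball with $I$, insert one parallel copy of $\cG_J$ for each strand, oriented like that strand. Extend by $K\times I$ outside the balls, and cap off $K$ with $D$. The result is an embedded framed grope $\cG$ of height $j$, bounded by the infected knot.

A loop on a top stage surface of $\cG$ can be pushed out of the neighborhood of $\cG_J$ that contains the parallel copies, without meeting $\cG_{j-1}$. There it is a product of conjugates of the meridian of the thickened bottom stage and of its inverse. This meridian is freely homotopic to $\eta_i$ in the complement of $D$. So the loop lies in $\pi_1(B^4\setminus\cG_{j-1})^{(r)}$, and Lemma~\ref{lem:raise} applies.
\end{proof}

We can now prove Theorem~\ref{thm:grope}. Define knots $L_0=J_n$ and $L_{k+1}=S(c,L_k)$. By (F5), $L_0$ bounds an embedded framed grope of height $2$. By induction and Proposition~\ref{prop:satellite} with $r=1$, the knot $L_k$ bounds one of height $k+2$.

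Stages $3,\dots,n$ of Section~\ref{sec:stages} amount to infecting $K_2$ by $L_{n-3}$ along the curves $\gamma_{\tau,3}$. The knot $L_{n-3}$ bounds a grope of height $j=n-1$, and $j\geq5$ because $n\geq6$. The curves $\gamma_{\tau,3}$ lie in the third derived subgroup for any slice disk of $K_2$. So Proposition~\ref{prop:satellite} with $r=3$ gives a grope of height $n+2$ bounded by $K_p$. If $p$ has an integer zero, Proposition~\ref{prop:yes} allows us to take $r=4$, and we obtain a grope of height $n+3$. \hfill$\square$

\end{document}
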